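\documentclass[11pt,a4paper]{amsart}
\usepackage[text={14.5cm,22cm},centering]{geometry}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Compressible Euler flows in convex domains]{Local well-posedness for irrotational compressible Euler flows in arbitrary convex domains}
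\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an inviscid gas enclosed in a rigid vessel whose wall is not smooth. Existence of solutions was known for sufficiently small corners and for special configurations with right angles. We prove that subsonic irrotational flow is locally well-posed in every bounded convex domain, in every dimension, with no further assumption on the boundary. For polygons, convexity is also necessary. Following the approach of Bocchi, Castro and Gancedo \cite{BCG} to the Muskat problem with contact points, we differentiate only in time and recover spatial information from the Neumann problem solved by the potential. The scheme closes thanks to a new gradient bound for linearized quasilinear Neumann problems in convex domains.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are concerned with the motion of a gas in a vessel that may have edges, vertices or worse singularities. The vessel is a bounded domain $\Omega\subset\R^n$, $n\ge2$. The density $\rho$ and the velocity $u$ obey the isentropic Euler equations
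\begin{equation}\label{euler}
\pa_t\rho+\dv(\rho u)=0,\qquad \rho(\pa_tu+u\cdot\nabla u)+\nabla(\rho^\gamma/\gamma)=0\qquad\text{in }\Omega,
\end{equation}
with $\gamma>1$. The wall is impermeable, so that
\begin{equation}\label{slip}
u\cdot\nu=0\qquad\text{on }\pa\Omega,
\end{equation}
where $\nu$ is the outward unit normal. The sound speed is $c_s=\rho^{(\gamma-1)/2}$. We study flows that are irrotational, $u=\nabla\phi$, and subsonic, $|u|<c_s$. For $n=\gamma=2$ the system also describes shallow water in a basin with vertical walls.

\subsection{Corners of the vessel}
Linear acoustics shows what to expect. In a planar sector of opening $\omega$ there are standing waves whose potential is $J_{\pi/\omega}(r)\cos(\pi\vartheta/\omega)$ in polar coordinates. Their velocity behaves like
\[
r^{\pi/\omega-1}\qquad\text{as }r\to0 .
\]
It is not Lipschitz at an obtuse corner, whereas the classical theory of quasilinear hyperbolic systems rests on a Lipschitz bound. On the other hand, the velocity and its time derivatives are bounded as long as $\omega\le\pi$. This suggests that the true threshold for \eqref{euler}-\eqref{slip} is convexity.

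\subsection{Main results}
We first state our result for Sobolev data. Theorem \ref{mainTh} is the full version. It treats a larger class of data, which is preserved by the flow.

\begin{theorem}\label{ThIntro}
Let $\Omega\subset\R^n$, $n\ge2$, be any bounded convex domain and let $N>n/2+1$ be an integer. Let $(\rho_0,u_0)\in H^N(\Omega)$, where $u_0$ is a gradient, $\inf\rho_0>0$ and $\sup|u_0|/c_s(\rho_0)<1$. Assume the compatibility conditions $\pa_t^ju(0)\cdot\nu=0$ a.e.\ on $\pa\Omega$ for $0\le j\le N-1$. Then, for some $T>0$, the problem \eqref{euler}-\eqref{slip} has a unique solution on $[0,T]$ that is uniformly subsonic, stays away from vacuum and satisfies
\[
(\rho,u),\ \pa_t(\rho,u)\in L^\infty((0,T)\times\Omega),\qquad \nabla(\rho,u),\ \pa_t^N(\rho,u)\in L^\infty(0,T;L^2(\Omega)).
\]
If the data are $\eps$-close in $H^N$ to a state of rest and $\eps$ is small, then $T\ge c/\eps$.
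\end{theorem}

The condition on $N$ is the classical one for smooth domains, and the Mach number may be arbitrarily close to $1$. The theorem covers all convex polygons and polyhedra, cylinders and cones, and convex bodies with a dense set of singular points. Theorem \ref{sharpTh} shows that our estimates fail in every non-convex polygon, even for small smooth data.

\begin{remark}
Away from the wall the flow may be rotational or supersonic. Suppose that an $H^N$ datum with positive density agrees near $\pa\Omega$ with one as in Theorem \ref{ThIntro}. Cut it off close to the wall and solve \eqref{euler} in $\R^n$ by \cite{Kato}. The solution of Theorem \ref{ThIntro} is bounded and $H^1$, so it conserves energy locally. By local weak-strong uniqueness \cite[Chapter V]{Daf}, the two solutions agree in an intermediate layer for a short time, and they can be glued. We do not treat vorticity or supersonic speeds at the wall itself.
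\end{remark}

\subsection{Previous results and main novelties}
In smooth domains, local well-posedness is due to Ebin \cite{Ebin}, Beir\~ao da Veiga \cite{BdV} and Schochet \cite{Sch}. See \cite{DH,SK,Koch} for quasilinear wave equations.

For domains with corners, the closest work is the memoir of Godin \cite{Godin}. He solves the planar Euler equations in Sobolev spaces when the angles are small enough, and he shows by examples that Sobolev regularity can be lost otherwise. Fang, Xiang and Xiao \cite{FXX} treat planar potential flow near a right angle by an extension argument. Both works allow curved sides that need not be convex, and \cite{Godin} allows vorticity at the wall. Right dihedral angles appear in the inflow-outflow problem of \cite{GS} and in the shock problem of \cite{FHXX}. A recent result on compressible water waves \cite{HLW} requires acute contact angles. To our knowledge, existence was open already for a regular pentagon or a regular tetrahedron.

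Our starting point is the paper of Bocchi, Castro and Gancedo \cite{BCG}. Within the energy framework of Guo and Tice \cite{GuoTice}, they commute the Muskat problem only with $\pa_t$. They then view the time derivative of the unknown as the datum of a Neumann problem for the potential. This problem is well behaved at every convex corner, so no restriction on the angle appears. We read the continuity equation in the same way, as a Neumann problem with datum $\pa_t\rho$. In smooth domains, combining time derivatives with elliptic regularity is classical for wave equations \cite{DH}. Here elliptic regularity stops almost at once, and there is no dissipation. What makes the approach viable is that the energy estimates require a pointwise bound on $\pa_tu$ but none on $\nabla u$.

Proving this bound is the main difficulty. Gradient bounds for the Neumann problem in convex domains are known for the Laplacian \cite{Mazya} and for isotropic quasilinear equations \cite{CM}. Estimates of this kind control $u$. However, $\pa_t\phi$ solves the \emph{linearized} equation. Its coefficients are anisotropic functions of $u$, and nearly flat edges show that they have no uniform modulus of continuity. Even continuous coefficients would not imply a gradient bound \cite{JMV}.

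Theorem \ref{theo-lip} nevertheless provides the bound. The oscillations of $u$ are square summable over scales, so only the errors that are linear in the oscillation are dangerous. Thanks to isotropy, these errors involve only derivatives of $u$ in directions along which the domain is almost invariant. We show that such derivatives are quadratically small. The idea of following the gradient from scale to scale, with square summable errors, is in the spirit of Maz'ya and McOwen \cite{MM}.

\subsection{General notation}
We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$ and sum over repeated indices. For $x\in\overline\Omega$ we set $D_r(x)=\Omega\cap B_r(x)$, and $\|h\|_{p,D}=(\fint_D|h|^p)^{1/p}$ is the averaged norm. Test functions are not required to vanish on $\pa\Omega$. A vector field $X$ is \emph{tangent} if $X\cdot\nu=0$ on $\pa\Omega$. For a smooth convex domain, $\II\ge0$ is the second fundamental form of the boundary. The letters $C$ and $c$ denote positive constants that may change from line to line.

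\subsection{Outline of the paper}
Section \ref{sec-form} reformulates the problem and defines the class of data. Section \ref{sec-energy} contains the energy equality and uniqueness. The elliptic estimates are proved in Section \ref{sec-ell}, and Section \ref{sec-NL} uses them to close the a priori estimate. The main results are proved in Section \ref{sec-main}. Two technical lemmas are deferred to Appendix \ref{appendix}.

\section{Potential and Neumann formulations}\label{sec-form}

\subsection{Potential formulation}
Let $b=|u|^2/2+\rho^{\gamma-1}/(\gamma-1)$ be the Bernoulli function. We take $U=(b,u)$ as the unknown. The density and the momentum are
\[
\rho(U)=\big((\gamma-1)(b-|u|^2/2)\big)^{1/(\gamma-1)},\qquad m(U)=\rho(U)u,
\]
and their derivatives satisfy
\begin{equation}\label{derivs}
\rho_b=\frac{\rho}{c_s^2},\qquad -\rho_u=m_b=\frac{\rho u}{c_s^2},\qquad A:=m_u=\rho\Big(\mathbb I-\frac{u\otimes u}{c_s^2}\Big).
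\end{equation}
When $u$ is a gradient, \eqref{euler}-\eqref{slip} is the case $F=\Pi=0$ of
\begin{equation}\label{sys}
\pa_tu+\nabla b=\nabla\Pi,\qquad \pa_t\rho+\dv m=F\quad\text{in }\Omega,\qquad m\cdot\nu=0\quad\text{on }\pa\Omega.
\end{equation}
The sources will serve only in an approximation argument. The last two conditions mean that $\int m\cdot\nabla\zeta=\int(\pa_t\rho-F)\zeta$ for all $\zeta\in H^1(\Omega)$.

The flow is subsonic exactly when $|u|^2/(2b)<\frac{\gamma-1}{\gamma+1}$. By a \emph{subsonic set} we mean
\[
\cK=\{b_-\le b\le b_+,\ |u|^2\le2\mu_0b\},\qquad 0<b_-<b_+,\quad 0<\mu_0<\tfrac{\gamma-1}{\gamma+1}.
\]
Such a set is compact and convex, and $\rho_b$ and $A$ are positive on it. A \emph{strong solution} is a solution of \eqref{sys} with $F=\Pi=0$ such that $u$ is a gradient, $U$ takes values in a subsonic set, and $\pa_tU$ is bounded.

We fix an integer $N>n/2+1$, so that $N\ge3$, and we put
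\[
a=2(N-1)>n,\qquad \frac1{p_j}=\frac{j-1}{a}\quad(1\le j\le N).
\]
Thus $p_1=\infty$, $p_2=a$ and $p_N=2$. The chain rule gives
\begin{equation}\label{chain}
\pa_t^j\rho=\rho_b\pa_t^jb-m_b\cdot\pa_t^ju+Q_j^0,\qquad \pa_t^jm=m_b\pa_t^jb+A\pa_t^ju+Q_j'.
\end{equation}
Here $Q_j=(Q^0_j,Q_j')$ is a sum of products $\pa_t^{j_1}U\cdots\pa_t^{j_l}U$ with $l\ge2$, $j_i\ge1$ and $\sum j_i=j$, multiplied by smooth functions of $U$. If $\pa_t^iU\in L^{p_i}$ for all $i$, H\"older's inequality shows that
\begin{equation}\label{holder}
\pa_t^{j_1}U\cdots\pa_t^{j_l}U\in L^p,\qquad \frac1p=\frac{j_1+\dots+j_l-l}{a}.
\end{equation}

\begin{definition}\label{def-adm}
Let $U^{(0)}=(b^{(0)},u^{(0)})$ take values in a subsonic set, with $u^{(0)}$ a gradient. We call it \emph{admissible} if there are $U^{(j)}\in L^{p_j}(\Omega)$, $1\le j\le N$, such that for $0\le j\le N-1$
\[
u^{(j+1)}=-\nabla b^{(j)},\qquad \int m^{(j)}\cdot\nabla\zeta=\int\rho^{(j+1)}\zeta\quad\text{for all }\zeta\in H^1(\Omega).
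\]
Here $\rho^{(j)}$ and $m^{(j)}$ are given by \eqref{chain} with $U^{(i)}$ in place of $\pa_t^iU$. The \emph{size} of the datum is $\sum_{j=1}^N\|U^{(j)}\|_{p_j}$.
\end{definition}

Since $\rho_b>0$, the $U^{(j)}$ are determined recursively by $U^{(0)}$.

\subsection{Neumann formulation}
At a fixed time we read the continuity equation as
\begin{equation}\label{neu}
\dv m(b,u)=f,\quad u=\nabla\phi\quad\text{in }\Omega,\qquad u\cdot\nu=0\quad\text{on }\pa\Omega,
\end{equation}
with $b$ and $f=F-\pa_t\rho$ regarded as given. Then $v=\pa_tu$ solves
\begin{equation}\label{lin}
\dv(Av+m_b\beta)=g,\quad v=\nabla\psi\quad\text{in }\Omega,\qquad (Av+m_b\beta)\cdot\nu=0\quad\text{on }\pa\Omega,
\end{equation}
with $\beta=\pa_tb$ and $g=\pa_tf$.

In these two problems we use the usual subsonic truncation \cite{Shi}. Given a subsonic set, let $\chi$ be smooth, concave and nondecreasing, with $\chi(\mu)=\mu$ on a neighborhood of $[0,\mu_0]$, and equal to a constant less than $\frac{\gamma-1}{\gamma+1}$ for large $\mu$. We replace $m$ by
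\begin{equation}\label{trunc}
m(b,u)=\varrho(b,|u|^2)u,\qquad \varrho=\big((\gamma-1)b\,(1-\chi(|u|^2/2b))\big)^{1/(\gamma-1)}.
\end{equation}
Nothing changes on the subsonic set. Since $\mu\chi'(\mu)\le\chi(\mu)$, the matrix $A=\varrho\,\mathbb I+2\varrho'u\otimes u$ is now uniformly elliptic for $b\in[b_-,b_+]$ and all $u\in\R^n$. Moreover $|m_b|\le C|u|$.

We shall also need the classical theory in smooth domains. With $b=\Pi-\pa_t\phi$, the system \eqref{sys} is a quasilinear wave equation in divergence form, with symmetric linearization and the conormal boundary condition. The following is therefore a special case of \cite[Theorem 1.1]{Koch}; see also \cite{SK}.

\begin{proposition}\label{prop-koch}
Let $\Omega$, $F$, $\Pi$ and the initial datum be smooth. Assume that the datum takes values in a subsonic set, that $u(0)$ is a gradient and that $\pa_t^jm(0)\cdot\nu=0$ for $j\le N-1$. Then \eqref{sys} has a maximal subsonic solution with $\pa_t^jU\in C([0,T^*);H^{N-j}(\Omega))$ for $j\le N$. If $T^*<\infty$, then either $U$ leaves every subsonic set or $\|\nabla_{t,x}U\|_\infty$ is unbounded.
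\end{proposition}

\section{Basic energy equalities}\label{sec-energy}

Time derivatives of a solution and differences of two solutions both satisfy systems of the form
\begin{equation}\label{linsys}
\begin{gathered}
\pa_tV+\nabla B=F',\qquad \pa_t(\mathsf aB-\mathsf e\cdot V+Q^0)+\dv M=F^0,\\
M=\mathsf eB+\mathsf AV+Q',\qquad M\cdot\nu=0,
\end{gathered}
\end{equation}
with $\mathsf A$ symmetric. No spatial derivative of the coefficients enters the associated energy equality.

\begin{proposition}\label{prop-energy}
Let $\Omega$ be a Lipschitz domain. Let $\mathsf a,\mathsf e,\mathsf A$ be Lipschitz in time with values in $L^\infty$, let $Q$ be Lipschitz in time with values in $L^2$, and let $F^0,F'\in L^2_{t,x}$. Then every weak solution $(B,V)\in C([0,T];L^2)$ of \eqref{linsys} satisfies
\begin{equation}\label{energy}
\begin{aligned}
\frac d{dt}\int\Big(\frac{\mathsf a}2B^2+\frac12\mathsf AV\cdot V+Q'\cdot V\Big)
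&=\int\Big(-\frac12\pa_t\mathsf a\,B^2+B\,\pa_t\mathsf e\cdot V+\frac12\pa_t\mathsf A\,V\cdot V\Big)\\
&\quad+\int\big(V\cdot\pa_tQ'-B\,\pa_tQ^0+BF^0+M\cdot F'\big).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
If $\pa_t(B,V)\in L^2_{t,x}$, then $B\in L^2_tH^1$. We test the second equation with $B$ and substitute $\nabla B=F'-\pa_tV$. The terms $\pm B\,\mathsf e\cdot\pa_tV$ cancel, and \eqref{energy} follows. In general we mollify in time and add the commutators to $Q$. By Friedrichs' lemma, they tend to zero in $L^2_{\rm loc}((0,T);L^2)$ together with their time derivatives.
\end{proof}

\begin{proposition}\label{prop-uniq}
Let $U_1,U_2$ be strong solutions in a Lipschitz domain, with values in a subsonic set $\cK$ and with $|\pa_tU_i|\le K$. Then, with $C$ depending only on $\cK$ and $\gamma$,
\[
\|U_1(t)-U_2(t)\|_2\le Ce^{CKt}\|U_1(0)-U_2(0)\|_2 .
\]
\end{proposition}

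\begin{proof}
The difference solves \eqref{linsys} with $Q=0$ and no sources. The coefficients are the averages of $\rho_b,m_b,A$ on the segment from $U_2$ to $U_1$, which lies in $\cK$. We conclude by \eqref{energy} and Gr\"onwall's inequality.
\end{proof}

\section{Elliptic estimates in $\Omega$}\label{sec-ell}

In this section $n\ge3$, and $\Omega$ is a smooth convex domain that contains a ball of radius $1/L_0$ and has diameter at most $L_0$. The function $m$ is given by \eqref{trunc}. We fix $q>n$ and a solution $u\in W^{1,q}(\Omega)$ of \eqref{neu} with
\begin{equation}\label{hypK}
b_-\le b\le b_+,\qquad \|\nabla b\|_q+\|f\|_q\le K .
\end{equation}
We write $A=A(b,u)$ and $\alpha=1-n/q$. \emph{Constants depend only on $n,q,L_0,K,b_\pm$, the function $m$ and the exponents involved.} Smoothness of $\Omega$ is used only to justify computations.

For $r\le1$ the set $D_r(x)$ is convex and contains a ball of radius $cr$. Hence the Sobolev and Poincar\'e inequalities hold on it uniformly. By bi-Lipschitz flattening and even reflection, the theory of equations with bounded measurable coefficients holds uniformly up to the wall. We use the local maximum principle, the weak Harnack inequality and the H\"older estimate \cite[Theorems 8.17, 8.18, 8.22]{GT}, Meyers' estimate \cite{Mey}, and the bounds on Green's functions of \cite{LSW}.

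\subsection{Averages adapted to the operator}\label{subsec-green}
Fix $x_0\in\overline\Omega$. By \cite{LSW} there are a uniform radius $r_0<1/L_0$ and a function $G$ on $D_{r_0}(x_0)$ such that
\[
c|x-x_0|^{2-n}\le G\le C|x-x_0|^{2-n},\qquad \int A\nabla G\cdot\nabla\zeta=\zeta(x_0)
\]
for Lipschitz $\zeta$ supported in $B_{r_0}(x_0)$. For a small $\theta$ and $k\ge0$ we set
\[
r_k=\theta^kr_0,\qquad D_k=D_{r_k}(x_0),\qquad \|\cdot\|_{p,k}=\|\cdot\|_{p,D_k},\qquad t_k=C_*r_k^{2-n}.
\]
We choose $C_*$ so that $\{G\ge t_k\}\subset B_{r_k/2}(x_0)$. We then require $\theta\le1/2$ to be so small that $t_{k+1}\ge3t_k$ and $G\ge3t_k$ on $D_{k+1}$.

Let $\Theta$ be smooth and concave, with $\Theta(t)=t$ for $t\le1$ and $\Theta$ constant for $t\ge2$. Define
\[
\zeta_k=t_{k+1}\Theta\Big(\frac G{t_{k+1}}\Big)-t_k\Theta\Big(\frac G{t_k}\Big),\qquad
\omega_k=-\frac1{t_k}\Theta''\Big(\frac G{t_k}\Big)A\nabla G\cdot\nabla G,
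\]
and write $\langle h\rangle_k=\int h\,\omega_k$. Testing the equation of $G$ with $1-\Theta'(G/t_k)$ shows that $\omega_k$ is a probability density. Testing it with $(\Theta'(G/t_{k+1})-\Theta'(G/t_k))h$ gives
\begin{equation}\label{flux}
\int A\nabla\zeta_k\cdot\nabla h=\langle h\rangle_{k+1}-\langle h\rangle_k .
\end{equation}

When working at scale $k$, we dilate so that $r_k=1$. The values of $u,v,b,\beta$ are unchanged, $f$ and $g$ are multiplied by $r_k$, and $\zeta_k$ is multiplied by $r_k^{n-2}$. After this dilation,
\begin{equation}\label{zeta}
0\le\zeta_k\le C,\qquad \zeta_k\ge c\ \text{ on }D_{k+1},\qquad |\nabla\zeta_k|\le\Gamma\sqrt{\zeta_k},\qquad \omega_k+\omega_{k+1}\le\Gamma^2,
\end{equation}
where $\Gamma=C|\nabla G|\mathbf 1_{\{t_k\le G\le2t_{k+1}\}}$ and the constants depend on $\theta$. The third inequality holds because $\zeta_k=S(G)$ with $S\ge0$ and $S''$ bounded, so that $(S')^2\le CS$. Caccioppoli's inequality gives $\|\Gamma\|_{2,k}\le C$.

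\subsection{Nonlinear Neumann problem}
For tangent $H^1$ fields $M$ and $X$, polarization of \cite[Theorem 3.1.1.1]{Gri} gives
\begin{equation}\label{grisvard}
\int_\Omega\pa_lM^i\,\pa_iX^l+\int_{\pa\Omega}\II(M,X)=\int_\Omega\dv M\,\dv X .
\end{equation}
We take $M=m(b,u)$ and use the symmetry of $\nabla u$. This yields
\begin{equation}\label{bochner}
\int_\Omega A\nabla u^l\cdot\nabla X^l+\int_{\pa\Omega}\varrho\,\II(u,X)=\int_\Omega E^{il}\pa_iX^l,\qquad E^{il}=f\delta_{il}-m_b^i\pa_lb .
\end{equation}
By convexity, the formula
\[
[X]_{D_r}^2=r^{2-n}\Big(\int_{D_r}|\nabla X|^2+\int_{\pa\Omega\cap B_r}\II(X,X)\Big)
\]
defines a seminorm on tangent fields. We write $[X]_k=[X]_{D_k}$.

\begin{proposition}\label{prop-nonlin}
We have $\|u\|_\infty+\|\nabla u\|_2\le C$. For every $x_0\in\overline\Omega$, $r\le1$ and $\kappa\in\R$,
\begin{gather}
\sup_{D_{r/2}(x_0)}(|u|^2-\kappa)_+\le C\fint_{D_r(x_0)}(|u|^2-\kappa)_++Cr^\alpha,\label{locmax}\\
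[u]_{D_r(x_0)}\le C,\qquad \int_0^1[u]^2_{D_r(x_0)}\frac{dr}r\le C.\label{square}
\end{gather}
\end{proposition}

\begin{proof}
Let $P=|u|^2$. Taking $X=\zeta u$ with $\zeta\ge0$ in \eqref{bochner} gives
\begin{equation}\label{subsol}
\frac12\int A\nabla P\cdot\nabla\zeta+c\int\zeta|\nabla u|^2+c\int_{\pa\Omega}\zeta\,\II(u,u)\le\int Eu\cdot\nabla\zeta+C\int|E|^2\zeta .
\end{equation}
Testing \eqref{neu} with $\phi$ gives $\|P\|_1\le C$. Note that $|E|\le C(|f|+|u||\nabla b|)$. For $\tilde q\in(n,q)$ and some finite $p$, the local maximum principle and H\"older's inequality give
\[
\sup P\le C(1+\|Eu\|_{\tilde q}+\|E\|_{\tilde q}^2)\le C(1+\|P\|_p)\le C+C(\sup P)^{1-1/p}.
\]
Hence $\|u\|_\infty+\|E\|_q\le C$. The same principle, applied to $P-\kappa$, gives \eqref{locmax}. Taking for $\zeta$ the constant $1$, or the square of a cut-off, gives the bounds on $\|\nabla u\|_2$ and $[u]_{D_r}$. Finally, $\zeta=\zeta_k$ and \eqref{flux}-\eqref{zeta} give
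\[
\langle P\rangle_{k+1}-\langle P\rangle_k+c[u]_{k+1}^2\le Cr_k^\alpha .
\]
Summing over $k$, for a fixed $\theta$, completes the proof of \eqref{square}.
\end{proof}

By \eqref{square}, $u$ is almost constant at most scales. We need this at all small scales. The proof adapts the argument of \cite{CCM} for harmonic functions of linear growth.

\begin{proposition}\label{prop-vmo}
For every $\eta>0$ there is a uniform $r_\eta>0$ such that $\|u-\fint_Du\|_{2,D}\le\eta$ whenever $D=D_r(x)$, $x\in\overline\Omega$ and $r\le r_\eta$.
\end{proposition}

\begin{proof}
Otherwise there are domains, solutions, centers and radii tending to $0$ for which the inequality fails. We translate the centers to the origin and dilate the radii to $1$. Along a subsequence, the domains converge locally to a convex domain $\Omega_\infty$ that contains an open cone with vertex $0$. The functions $b$ converge locally uniformly to a constant, and $f,E\to0$ in $L^q$.

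By Proposition \ref{prop-nonlin}, the velocities converge locally in $L^2$ to a bounded field $u=\nabla\phi$, and their gradients converge weakly. The limit is not constant. It solves \eqref{neu} weakly in $\Omega_\infty$ with $f=0$, and $|u|^2$ is a subsolution by \eqref{subsol}. From \eqref{square} and Fatou's lemma,
\[
\int_0^\infty\Big(L^{2-n}\int_{D_L(0)}|\nabla u|^2\Big)\frac{dL}L<\infty .
\]
By Poincar\'e's inequality, there are $e\in\R^n$ and a sequence $L\to\infty$ with $\fint_{D_L}|u-e|^2\to0$. The weak Harnack inequality for $\sup|u|^2-|u|^2$ shows that $\fint_{D_L}|u|^2\to\sup|u|^2$. Therefore $|e|=\sup|u|>0$.

The sets $L^{-1}\overline{\Omega}_\infty$ decrease to a closed convex cone $\mathcal C$ with nonempty interior. Since $m(b,e)$ is a positive multiple of $e$, rescaling the equation gives $\int_{\mathcal C}e\cdot\nabla\zeta=0$ for $\zeta\in C_c^\infty(B_1)$. Thus $\mathcal C$ contains the line $\R e$. By convexity, $\Omega_\infty$ is invariant under translation by $e$.

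It follows that
\[
\phi(x+e)-\phi(x)=\int_0^1e\cdot u(x+te)\,dt
\]
is a bounded solution of a homogeneous uniformly elliptic conormal problem in $\Omega_\infty$. The H\"older estimate on large balls shows that it is constant. Averaging over $D_{L/2}$, we find that the constant is $|e|^2$. As $|u|\le|e|$, this forces $u=e$, a contradiction.
\end{proof}

Since $b$ is H\"older continuous, the mean oscillation of $A$ also vanishes uniformly at small scales. Therefore the $L^p$ estimates of Lemma \ref{lemma-Lp} hold for $A$, with uniform constants. In particular, in \eqref{zeta} we have
\begin{equation}\label{Gamma}
\|\Gamma\|_{p,k}\le C\qquad\text{for every }p<\infty .
\end{equation}

\subsection{Linearized Neumann problem}
We now reach the endpoint $p=\infty$.

\begin{theorem}\label{theo-lip}
Let $u$ solve \eqref{neu} under \eqref{hypK}. Then every solution $v\in W^{1,q}(\Omega)$ of \eqref{lin} satisfies
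\[
\|v\|_\infty\le C\big(\|\beta\|_{W^{1,q}}+\|g\|_q\big).
\]
\end{theorem}

We normalize $\|\beta\|_{W^{1,q}}+\|g\|_q\le1$, fix $x_0\in\overline\Omega$ and use the notation of Section \ref{subsec-green}. Constants denoted by $C_0$ are independent of $\theta$. We use the exponents $2^*=\frac{2n}{n-2}$, $p_*=\frac{2n}{n-1}$ and $s=\frac{2n}{2n-1}$, which satisfy
\[
\frac12+\frac1{p_*}=\frac1s=1-\frac1{2n},\qquad \frac1{2^*}+\frac1{2n}=\frac1{p_*}.
\]
Let $u_k$ and $v_k$ be the means of $u$ and $v$ on $D_k$, and set
\[
\eps_k^2=[u]_k^2+r_k^\alpha,\qquad \ell_k=1+\|v\|_{8n,k}.
\]
By \eqref{square} and a comparison of volumes,
\begin{equation}\label{sumeps}
\sum_k\eps_k^2\le C,\qquad \eps_{k+1}\le C\eps_k,\qquad \ell_{k+1}\le C_0\theta^{-1/8}\ell_k .
\end{equation}
After dilating to $r_k=1$, we also have
\begin{equation}\label{small}
\|u-u_k\|_{2^*,k}\le C\eps_k,\qquad \big\||E|+|g|+|\nabla b|+|\nabla\beta|\big\|_{q,k}\le C\eps_k^2 .
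\end{equation}

For a constant vector $\xi$ we introduce two seminorms:
\[
\sigma_k(\xi)=r_k\|\nabla(\xi\cdot u)\|_{s,k},\qquad
\tau_k(\xi)=\inf\big\{\|X-\xi\|_{p_*,k}+[X]_k:\ X\in H^1(D_k)\text{ tangent}\big\}.
\]
Since $\nabla(\xi\cdot u)=(\xi\cdot\nabla)u$, the first one measures the derivative of $u$ in the direction $\xi$. The second one measures how far the domain is from being invariant in that direction. Clearly
\begin{equation}\label{trivial}
\sigma_k(\xi)\le C\eps_k|\xi|,\qquad |\xi\cdot(u_{k+1}-u_k)|\le C\sigma_k(\xi),\qquad \tau_k(u_k)\le C\eps_k .
\end{equation}
Finally, we put
\[
d_k=\|v-v_k\|_{p_*,k}+\tau_k(v_k),\qquad Y_k=\ell_k\sigma_k(v_k)+\ell_k^2\sigma_k(u_k).
\]
By \eqref{trivial}, $Y_k\le C\eps_k\ell_k^2$, but this bound cannot be summed. The next lemma shows that $Y_k$ is in fact of second order.

\begin{lemma}\label{lemma-Y}
If $\theta$ is small enough, then $Y_{k+1}\le\frac12Y_k+C(\eps_k\ell_kd_k+\eps_k^2\ell_k^2)$.
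\end{lemma}

\begin{proof}
Dilate to $r_k=1$. Let $X$ be tangent and let $\zeta$ vanish outside $D_k$, so that $\|\zeta\|_\infty\le C\|\nabla\zeta\|_{2n}$. Applying \eqref{bochner} to $\zeta X$ gives
\begin{align*}
\int A\nabla(\xi\cdot u)\cdot\nabla\zeta={}&\int(\xi-X)^lA\nabla u^l\cdot\nabla\zeta-\int\zeta A\nabla u^l\cdot\nabla X^l\\
&-\int_{\pa\Omega}\zeta\varrho\,\II(u,X)+\int E^{il}\pa_i(\zeta X^l).
\end{align*}
We use H\"older's inequality, the Cauchy-Schwarz inequality for $\II$, and \eqref{small}. After taking the infimum over $X$, the left-hand side is bounded by $C\Lambda\|\nabla\zeta\|_{2n}$, where $\Lambda=\eps_k\tau_k(\xi)+\eps_k^2|\xi|$. By the Hahn-Banach theorem it equals $\int H\cdot\nabla\zeta$ for some $H$ with $\|H\|_s\le C\Lambda$.

By \eqref{Lp} we can thus write $\xi\cdot u=z_1+z_2$, where $\|\nabla z_1\|_s\le C\Lambda$ and $z_2$ solves the homogeneous problem in $D_k$. By \eqref{Lploc},
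\[
\|\nabla z_2\|_{s,k+1}\le C_0\theta^{-1/8}\|\nabla z_2\|_{8n,D_{1/2}(x_0)}\le C_0\theta^{-1/8}\|\nabla z_2\|_{s,k}.
\]
Multiplying by $r_{k+1}=\theta$, we obtain
\[
\sigma_{k+1}(\xi)\le C_0\theta^{7/8}\sigma_k(\xi)+C\big(\eps_k\tau_k(\xi)+\eps_k^2|\xi|\big).
\]
We apply this to $\xi=v_k$ and $\xi=u_k$. By \eqref{trivial}, $\sigma_{k+1}(v_{k+1}-v_k)\le C\eps_kd_k$ and $\sigma_{k+1}(u_{k+1}-u_k)\le C\eps_k^2$. Together with \eqref{sumeps}, this gives the claim with $C_0\theta^{5/8}$ in place of $\frac12$.
\end{proof}

From now on $\theta$ is fixed. We freeze the coefficients at scale $k$ and define
\[
A_k=A(b(x_0),u_k),\qquad J_k=\beta(x_0)\,m_b(b(x_0),u_k),\qquad \cW_k(w)=A_kw\cdot w+2J_k\cdot w .
\]
The isotropic form \eqref{trunc} of $m$ implies that, with $\varrho_k=\varrho(b(x_0),|u_k|^2)$,
\begin{equation}\label{isotropy}
A_kw+J_k=\varrho_kw+\lambda u_k\quad\text{for some scalar }\lambda\text{ with }|\lambda|\le C(1+|w|).
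\end{equation}
The numbers $W_k=\langle\cW_k(v)\rangle_k$ are almost decreasing.

\begin{lemma}\label{lemma-W}
We have $W_{k+1}-W_k+c\,d_{k+1}^2\le C(Y_k+\eps_k\ell_kd_k+\eps_k^2\ell_k^2)$.
\end{lemma}

\begin{proof}
Dilate to $r_k=1$. We write $\eps,\ell,d,\zeta$ for $\eps_k,\ell_k,d_k,\zeta_k$, and we set $\mathcal R=Y_k+\eps\ell d+\eps^2\ell^2$.

\emph{Step 1: a comparison field.} Let $R=(A-A_k)(v-v_k)\mathbf 1_{D_k}$. Let $y$ solve the constant-coefficient problem $\int A_k\nabla y\cdot\nabla h=\int R\cdot\nabla h$ for all $h\in H^1(\Omega)$. By \eqref{small} and \eqref{Lp},
\begin{equation}\label{ybounds}
\|\nabla y\|_s\le C\eps d,\qquad \|\nabla y\|_{p_*}\le C\eps\ell,\qquad \|\nabla y\|_{8n}\le C\ell .
\end{equation}
On $D_k$ we put
\[
w=v+\nabla y,\qquad J=(A-A_k)v_k+m_b\beta,\qquad M=A_kw+J .
\]
Then $M=(Av+m_b\beta)+(A_k\nabla y-R)$. Hence $M$ is tangent and $\dv M=g$. Since $\Omega$ is smooth, $w$ and $M$ are $W^{1,q}$ away from $\pa B_1(x_0)$. The chain rule gives
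\begin{equation}\label{Jbounds}
\begin{gathered}
\|J-J_k\|_{2^*,k}+\|\nabla J\|_{2,k}\le C\eps\ell,\\
|(M\cdot\nabla)J|\le C\ell\big(|(M\cdot\nabla)u|+|M||\nabla b|+|M||\nabla\beta|\big).
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{Mclose}
\|M-A_kv-J_k\|_{p_*,k}\le C\eps\ell,\qquad \|M\|_{8n,k}+\|w\|_{8n,k}\le C\ell .
\end{equation}

\emph{Step 2: the identity for $M$.} We apply \eqref{grisvard} with $X=\zeta M$ and find
\begin{equation}\label{idM}
\int\zeta\tr\big((\nabla M)^2\big)+\int_{\pa\Omega}\zeta\,\II(M,M)+\int\nabla\zeta\cdot(M\cdot\nabla)M=\int(\zeta g^2+gM\cdot\nabla\zeta).
\end{equation}
The right-hand side is at most $C\eps^2\ell$. Since $\nabla w$ is symmetric and $A_k$ is positive,
\[
\tr\big((\nabla M)^2\big)\ge c(|\nabla w|^2+|\nabla M|^2)-C|\nabla J|^2 .
\]
The symmetry of $\nabla w$ also gives
\[
(M\cdot\nabla)M=\tfrac12A\nabla\big(\cW_k(w)\big)+Z+(M\cdot\nabla)J,
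\]
where $|Z|\le C|\nabla w|\big(|J-J_k|+|A-A_k|(1+|w|)\big)$. We estimate the contributions of these three terms to \eqref{idM}.

By \eqref{flux}, the first one contributes $\frac12\big(\langle\cW_k(w)\rangle_{k+1}-\langle\cW_k(w)\rangle_k\big)$. By \eqref{zeta}, \eqref{Gamma} and \eqref{ybounds}, replacing $w$ by $v$ in this expression costs at most $C\ell\|\nabla y\|_s\le C\eps\ell d$.

For the second one, $|\nabla\zeta|\le\Gamma\sqrt\zeta$ gives
\[
\int|\nabla\zeta||Z|\le C\eps\ell\Big(\int\zeta|\nabla w|^2\Big)^{1/2}.
\]
This is absorbed by the first term of \eqref{idM}, up to $C\eps^2\ell^2$.

For the third one, let $\xi=A_kv_k+J_k$. By \eqref{Mclose}, $\|M-\xi\|_{p_*,k}\le C(d+\eps\ell)$. By \eqref{isotropy}, $\ell\sigma_k(\xi)\le CY_k$. Hence \eqref{Jbounds} and \eqref{small} give
\[
\int|\nabla\zeta||(M\cdot\nabla)J|\le C\ell\big(\sigma_k(\xi)+\eps(d+\eps\ell)+\eps^2\ell\big)\le C\mathcal R .
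\]
Since $\zeta\ge c$ on $D_{k+1}$, we conclude that
\begin{equation}\label{step2}
\langle\cW_k(v)\rangle_{k+1}-W_k+c[M]_{k+1}^2\le C\mathcal R .
\end{equation}

\emph{Step 3: changing the frozen coefficients.} Let $\delta=u_{k+1}-u_k$, so that $|\delta|\le C\eps$. Then
\[
\big|\langle(\cW_{k+1}-\cW_k)(v)\rangle_{k+1}-(\cW_{k+1}-\cW_k)(v_k)\big|\le C\eps\ell d .
\]
The number $\cW_k(v_k)$ depends on $u_k$ only through $|u_k|^2$ and $u_k\cdot v_k$. Taylor's formula and \eqref{trivial} therefore give
\[
|(\cW_{k+1}-\cW_k)(v_k)|\le C\big(\ell^2|u_k\cdot\delta|+\ell|v_k\cdot\delta|+\ell^2|\delta|^2\big)\le C\mathcal R .
\]
Thus we may replace the first term of \eqref{step2} by $W_{k+1}$.

\emph{Step 4: control of $d_{k+1}$.} The Sobolev-Poincar\'e inequality for $M$ on $D_{k+1}$ and \eqref{Mclose} give
\[
\|v-v_{k+1}\|_{p_*,k+1}+\|M-A_kv_{k+1}-J_k\|_{p_*,k+1}\le C([M]_{k+1}+\eps\ell).
\]
By \eqref{isotropy}, $A_kv_{k+1}+J_k=\varrho_kv_{k+1}+\lambda u_k$ with $|\lambda|\le C\ell$. We use the tangent field $X=(M-\lambda u)/\varrho_k$ in the definition of $\tau_{k+1}(v_{k+1})$. This gives $d_{k+1}\le C([M]_{k+1}+\eps\ell)$, and the lemma follows.
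\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-lip}]
By \eqref{Lp}, $\ell_0\le C$. Hence $|W_0|+Y_0+d_0\le C$, where we take $X=0$ in $\tau_0$. Summing Lemma \ref{lemma-Y}, we get for every $j$
\[
\sum_{k<j}Y_k\le C+C\sum_{k<j}(\eps_k\ell_kd_k+\eps_k^2\ell_k^2).
\]
We now sum Lemma \ref{lemma-W} and absorb the terms $\eps_k\ell_kd_k$ by Young's inequality. This yields
\[
W_j+c\,d_j^2\le C+C\sum_{k<j}\eps_k^2\ell_k^2 .
\]
We have $W_j\ge c|\langle v\rangle_j|^2-C$ and $|\langle v\rangle_j-v_j|\le Cd_j$. So the left-hand side controls $\|v\|_{2,j}^2$ up to a constant. Moreover, $\ell_{j+1}\le C(1+\|v\|_{2,j})$ by \eqref{Lploc}. Therefore
\[
\ell_{j+1}^2\le C+C\sum_{k<j}\eps_k^2\ell_k^2 .
\]
Since $\sum\eps_k^2\le C$, the discrete Gr\"onwall inequality gives $\ell_j\le C$ for all $j$. Letting $j\to\infty$, we obtain $|v(x_0)|\le C$.
\end{proof}

\section{Terms in the energy equalities}\label{sec-NL}

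Let $\Omega$ be as in Section \ref{sec-ell} and let $U$ be given by Proposition \ref{prop-koch}. We introduce the basic energy, the improved norm and the norm of the nonlinear terms:
\[
\cE=\sum_{j=1}^N\|\pa_t^jU\|_2^2,\qquad \cA=\sum_{j=1}^N\|\pa_t^jU\|_{p_j},\qquad \cQ=\sum_{j=2}^N\|Q_j\|_{p_j}.
\]
They are continuous in time, because $H^{N-j}\subset L^{p_j}$. We fix $q\in(n,a)$ and set
\[
q_0=q,\qquad \frac1{q_j}=\min\Big(\frac12,\frac1q+\frac1{p_j}\Big)\quad(1\le j\le N-1).
\]
For $j\ge1$, either $q_j=2$ or $2<q_j<p_{j+1}$. We assume that the sources vanish for $t\ge1$ and we measure them by
\begin{equation}\label{sourcenorm}
\delta=\sum_{j=0}^{N-1}\sup_t\|\pa_t^j(F,\nabla\Pi)\|_{q_j}+\int_0^1\|\pa_t^N(F,\nabla\Pi)\|_2\,dt .
\end{equation}

\begin{proposition}\label{prop-apriori}
Let $T\le T^*$ be finite and $\delta\le1$. Suppose that on $[0,T)$ the solution takes values in a subsonic set $\cK'$, that $\cA(0)\le K$ and that $T\sup\cA\le1$. Then $T<T^*$, and
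\begin{equation}\label{apriori}
\cA(t)\le C\Big(\cA(0)+\delta+\int_0^t(\cA^2+\cA^{N+1})\Big)\qquad\text{for }t\le T,
\end{equation}
where $C$ depends only on $n,N,\gamma,L_0,\cK'$ and $K$.
\end{proposition}

\begin{proof}
Let $\mathcal N(t)$ denote the bracket in \eqref{apriori}. Each term of $\pa_tQ_j$ has at least two factors, of total order $j+1$. By \eqref{holder},
\[
\|\pa_tQ_j\|_{p_j}\le C(\cA^2+\cA^{N+1}),\qquad\text{so that}\qquad \cQ\le C\mathcal N .
\]
By \eqref{chain}, $\pa_t^jU$ solves \eqref{linsys} with $(\mathsf a,\mathsf e,\mathsf A)=(\rho_b,m_b,A)$ and $Q=Q_j$. The time derivatives of these coefficients are bounded by $C\cA$. Integrating \eqref{energy}, we get $\cE(t)\le C\mathcal N(t)\big(\mathcal N(t)+\sup_{[0,t]}\cE^{1/2}\big)$. Hence $\cE^{1/2}\le C\mathcal N$.

Next we bound $\cA$. We have $\|\pa_tU(t)\|_q\le C\cA(0)+Ct\sup\cA\le C$. By \eqref{sys}, this gives \eqref{h ypK} with a uniform constant, so Section \ref{sec-ell} applies at each time. Let $1\le j\le N-1$. Then
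\begin{gather*}
\nabla\pa_t^jb=\nabla\pa_t^j\Pi-\pa_t^{j+1}u,\\
\dv\big(A\pa_t^ju+m_b\pa_t^jb+Q_j'\big)=\pa_t^jF-\pa_t^{j+1}\rho,
\end{gather*}
and the flux in the second equation is tangent. We apply the Sobolev embedding $W^{1,q_j}\subset L^{p_j}$ to the first equation. To the second one we apply \eqref{Lp} if $j\ge2$, and Theorem \ref{theo-lip} if $j=1$, noting that $Q_1=0$. This gives
\[
\|\pa_t^jU\|_{p_j}\le C\big(\|\pa_t^{j+1}U\|_{q_j}+\cE^{1/2}+\cQ+\delta\big).
\]
By interpolation, $\|\pa_t^{j+1}U\|_{q_j}\le\eta\cA+C_\eta\cE^{1/2}$ for every $\eta>0$. Summing over $j$ and taking $\eta$ small proves \eqref{apriori} on $[0,T)$.

It remains to show that $T<T^*$. For this, the constants may depend on the smoothness of $\Omega$ and of the sources, and we use the classical theory of conormal problems \cite{Lie}. Since $\nabla b$ and $f$ are bounded, $u$ is bounded in $W^{1,p}$ for every $p<\infty$. Then \eqref{lin} shows that $\pa_tU$ is bounded in $W^{1,q}$. So $f$ and $\nabla b$ are bounded in a H\"older space, and Schauder's estimate bounds $\nabla u$. Proposition \ref{prop-koch} gives $T<T^*$.
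\end{proof}

\section{Main results}\label{sec-main}

\begin{theorem}\label{mainTh}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex domain and let $N>n/2+1$ be an integer. Let $U^{(0)}$ be admissible, with values in a subsonic set $\cK$ and with size at most $\cA_0\in(0,K]$. Then there is a unique strong solution with $U(0)=U^{(0)}$ on $[0,T]$, where $T=c/\cA_0$. It satisfies $\nabla U\in L^\infty(0,T;L^2)$ and
\[
\sum_{j=1}^N\|\pa_t^jU\|_{L^\infty(0,T;L^{p_j})}\le C\cA_0 .
\]
For every $t\in[0,T]$, $U(t)$ is admissible, with size at most $C\cA_0$. Two such solutions obey $\|U_1(t)-U_2(t)\|_2\le C\|U_1(0)-U_2(0)\|_2$. The constants, and a subsonic set containing the values of $U$, depend only on $n,N,\gamma,\cK,K$ and the inradius and diameter of $\Omega$.
\end{theorem}

\begin{proof}
Uniqueness and the $L^2$ estimate follow from Proposition \ref{prop-uniq}. Assume first that $n\ge3$. Let $\Omega_k\uparrow\Omega$ be smooth convex domains with a common $L_0$. Functions on $\Omega_k$ are extended by zero when we speak of $L^p$ convergence. Let $\cK'$ be a subsonic set containing $\cK$ in its interior, and truncate $m$ outside $\cK'$. The main task is to construct compatible data on $\Omega_k$.

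\emph{Step 1: the initial state.} Put $\tilde p_j=\min(a,p_{j+1})$. For $0\le j\le N-1$, choose $b_k^{(j)},f_k^{(j)}\in C^\infty(\overline\Omega)$ such that
\[
b_k^{(j)}\to b^{(j)}\ \text{ in }W^{1,\tilde p_j},\qquad f_k^{(j)}\to-\rho^{(j+1)}\ \text{ in }L^{\tilde p_j},\qquad \int_{\Omega_k}f_k^{(j)}=0 .
\]
This is possible because $\int_\Omega\rho^{(j+1)}=0$. Let $u_k^{(0)}$ solve \eqref{neu} in $\Omega_k$ with data $b_k^{(0)}$ and $f_k^{(0)}$. It exists by convex minimization, and it is smooth \cite{Lie}. The bound \eqref{hypK} holds uniformly in $k$.

Test functions on $\Omega_k$ extend to $\Omega$ with uniform Sobolev bounds. Subtracting the weak formulations, we get
\[
\int_{\Omega_k}\big(m(b_k^{(0)},u_k^{(0)})-m(b_k^{(0)},u^{(0)})\big)\cdot\nabla\zeta=o(1)\|\nabla\zeta\|_{L^2(\Omega_k)}.
\]
By monotonicity, $u_k^{(0)}\to u^{(0)}$ in $L^2$. By Proposition \ref{prop-nonlin}, these fields are uniformly bounded.

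We apply \eqref{locmax} with $\kappa=2\mu_0\sup_{\Omega\cap B_r(x_0)}b^{(0)}$, and let first $k\to\infty$ and then $r\to0$. Since $b^{(0)}$ is Lipschitz, we obtain
\[
\limsup_k\ \sup_{\Omega_k}\big(|u_k^{(0)}|^2-2\mu_0b_k^{(0)}\big)\le0 .
\]
So there is a uniform $\kappa_0\in(0,1)$ such that, for large $k$, the values of $U_k^{(0)}$ are at distance at least $\kappa_0$ from the complement of $\cK'$.

\emph{Step 2: the time derivatives.} For $j=1,\dots,N-1$ in turn, let $u_k^{(j)}$ be the smooth gradient field that solves the linear problem
\[
\dv m_k^{(j)}=f_k^{(j)}\quad\text{in }\Omega_k,\qquad m_k^{(j)}\cdot\nu=0\quad\text{on }\pa\Omega_k .
\]
Theorem \ref{theo-lip} gives $\|u_k^{(1)}\|_\infty\le C\cA_0$ for large $k$.

We claim that $u_k^{(j)}\to u^{(j)}$ in $L^p$ with $p=\tilde p_{j-1}$. Suppose that this holds for the lower indices. Then, by \eqref{holder} and dominated convergence, the terms of $m_k^{(j)}$ that do not contain $u_k^{(j)}$ converge in $L^p$, and so does $A(U_k^{(0)})u^{(j)}$. Subtracting the weak formulations as before,
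\[
\int_{\Omega_k}A(U_k^{(0)})(u_k^{(j)}-u^{(j)})\cdot\nabla\zeta=o(1)\|\nabla\zeta\|_{L^{p'}(\Omega_k)}.
\]
The claim now follows from \eqref{Lp}.

Finally, set $u_k^{(N)}=-\nabla b_k^{(N-1)}$, and define $b_k^{(N)}$ by $\rho_k^{(N)}=-f_k^{(N-1)}$. Then $U_k^{(N)}\to U^{(N)}$ in $L^2$.

\emph{Step 3: the sources.} Consider the defects
\[
F_k^{(j)}=\rho_k^{(j+1)}+f_k^{(j)},\qquad \nabla\Pi_k^{(j)}=u_k^{(j+1)}+\nabla b_k^{(j)}.
\]
They are smooth, they tend to zero in $L^{\tilde p_j}$ for $j\le N-2$, and they vanish for $j=N-1$. Lemma \ref{lemma-lift} provides smooth sources $F_k,\Pi_k$ with these time derivatives at $t=0$, whose norms \eqref{sourcenorm} satisfy $\delta_k\to0$.

With these sources, the time derivatives at $t=0$ computed from \eqref{sys} are exactly the $U_k^{(j)}$. The compatibility conditions therefore hold. Proposition \ref{prop-koch} gives solutions $U_k$ with $\cA_k(0)\le C\cA_0$.

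\emph{Step 4: passage to the limit.} As long as $t\sup_{[0,t]}\cA_k\le\kappa_0$, the solution $U_k$ stays in $\cK'$. For large $k$, Proposition \ref{prop-apriori} then shows that it can be continued and that
\[
\cA_k(t)\le C_1\cA_0+C_1\int_0^t(\cA_k^2+\cA_k^{N+1}).
\]
By a continuity argument, $U_k$ exists on $[0,c/\cA_0]$ and satisfies $\cA_k\le2C_1\cA_0$ there, provided $c$ is small.

By \eqref{sys} and Proposition \ref{prop-nonlin}, $U_k(t)$ is bounded in $H^1(\Omega_k)$. So a subsequence converges in $C([0,T];L^2)$ to a limit $U$. This limit is a strong solution with datum $U^{(0)}$, and it inherits the bounds.

By interpolation in time, $\pa_t^jU_k\to\pa_t^jU$ in $C([0,T];L^2)$ for $j\le N-1$. For fixed $t$, a further subsequence of $\pa_t^NU_k(t)$ converges weakly in $L^2$. This term enters \eqref{chain} linearly, so the relations of Definition \ref{def-adm} pass to the limit. Thus $U(t)$ is admissible.

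\emph{Step 5: two dimensions.} If $n=2$, the datum is admissible in the convex domain $\Omega\times(0,1)\subset\R^3$, with the same $N\ge3$ and zero vertical velocity. We solve there and reflect the solution to $\Omega\times(\R/2\mathbb Z)$. The proof of Proposition \ref{prop-uniq} applies on this set. Hence the solution is invariant under vertical translations and reflections, and so it is planar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThIntro}]
The usual product estimates give $U^{(j)}\in H^{N-j}\subset L^{p_j}$, and Leibniz' rule gives $m^{(j)}\cdot\nu=0$ for $j\le N-1$. So the datum is admissible. Near a state of rest its size is at most $C\eps$. Theorem \ref{mainTh} now gives the solution, and its uniqueness among irrotational flows.
\end{proof}

We end by showing that the estimates of Theorem \ref{mainTh} characterize convexity among polygons.

\begin{theorem}\label{sharpTh}
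Let $\Omega\subset\R^2$ be a polygon with an angle $\omega\in(\pi,2\pi)$. Let $U_*=(b_*,0)$ be an interior point of a subsonic set $\cK$, and let $T,K>0$. There is $w_1\in C_c^\infty(\Omega)$ such that, for all small $\eps>0$, no strong solution on $[0,T]$ with datum $(b_*-\eps w_1,0)$ takes values in $\cK$ and satisfies $|\pa_tU|\le K$.
\end{theorem}

\begin{proof}
Use polar coordinates at the corner, with $0<\vartheta<\omega$, and set $\lambda=\pi/\omega<1$. The function $S=r^{-\lambda}\cos\lambda\vartheta$ is harmonic, satisfies the Neumann condition, and is square integrable near the corner. Choose $h$ smooth and compactly supported in the open sector, with $\int h=0$ and $\int hS=1$. Let $w_1=h(\cdot/\delta)$, with $\delta$ small. Suppose that solutions exist along a sequence $\eps\to0$.

Proposition \ref{prop-uniq} gives $\|U-U_*\|_2\le C\eps$. For a short time, $U$ agrees with the smooth solution in $\R^2$. Comparing $U$ with its time translates therefore gives $\|\pa_tU\|_2\le C\eps$.

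At almost every time, $u$ is $H^1$ away from the vertices, by reflection and difference quotients. There \eqref{bochner} holds with $\II=0$ and $\|E\|_2\le C\eps$. Taking $X=\zeta^2u$, with $0\le\zeta\le1$ vanishing near the vertices, we get
\[
\int\zeta^2|\nabla u|^2\le C\eps^2+C\|u\|_\infty^2\int|\nabla\zeta|^2 .
\]
Points have zero capacity in the plane, so $\|\nabla u\|_2\le C\eps$.

Thus $(U-U_*)/\eps$ converges along a subsequence to $(-\pa_tw,\nabla w)$, where $w\in L^\infty(0,T;H^2)$ solves
\[
\pa_t^2w=c_s(U_*)^2\Delta w,\qquad \pa_\nu w=0,\qquad (w,\pa_tw)(0)=(0,w_1).
\]
Up to a time $t_0\le T$ independent of $\delta$, $w$ is supported in a neighborhood of the corner where $\Omega$ is a sector. Since $\nabla w\in L^p$ for all finite $p$ and $\int_0^\omega\cos\lambda\vartheta\,d\vartheta=0$, the corner does not contribute to Green's formula. Hence $\int S\Delta w=0$, and
\[
\int w(t_0)S=t_0\int w_1S=t_0\delta^{2-\lambda}.
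\]
On the other hand, Poincar\'e's inequality gives $|\int w_1\zeta|\le C\delta^2\|\nabla\zeta\|_2$. By the spectral theorem for the Neumann Laplacian, $\|w(t_0)\|_2\le C\delta^2$. Therefore $t_0\le C\delta^\lambda$ with $C$ independent of $\delta$. This is false if $\delta$ was chosen small enough.
\end{proof}

\appendix
\section{Technical estimates}\label{appendix}

For the Laplacian, the first lemma is due to Geng and Shen \cite{GenS}. We prove the version we need by the perturbation method of \cite{CP}, in the form given in \cite{AM}.

\begin{lemma}\label{lemma-Lp}
Let $\Omega$ be as in Section \ref{sec-ell}, let $A$ be a continuous, symmetric, uniformly elliptic matrix field, and let $1<p<\infty$. For $H\in L^p$, the problem $\int A\nabla z\cdot\nabla\zeta=\int H\cdot\nabla\zeta$ for all $\zeta$ has a solution $z\in W^{1,p}$, unique up to a constant, and
\begin{equation}\label{Lp}
\|\nabla z\|_p\le C\|H\|_p .
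\end{equation}
If $1<s\le p$, $q>n$, $r\le1$, and $\int A\nabla z\cdot\nabla\zeta=\int(H\cdot\nabla\zeta+g\zeta)$ for all $\zeta$ supported in $B_r$, then
\begin{equation}\label{Lploc}
\|\nabla z\|_{p,D_{r/2}}\le C\big(\|\nabla z\|_{s,D_r}+\|H\|_{p,D_r}+r\|g\|_{q,D_r}\big).
\end{equation}
The constants depend only on $n$, $L_0$, the exponents, the ellipticity, and the rate at which the mean oscillation of $A$ on the sets $D_r(x)$ tends to zero.
\end{lemma}

By the Hahn-Banach theorem, \eqref{Lp} applies to any right-hand side bounded by a multiple of $\|\nabla\zeta\|_{p'}$.

\begin{proof}
By duality it suffices to prove \eqref{Lp} for $p>2$. The classical theory gives $\nabla z\in L^p$, so only the constant is at issue. Fix $\eta\in(0,1)$ and set $\Psi=|\nabla z|^2+\eta^{-1}|H|^2$.

Given $D_r(x)$, let $\bar A$ be the mean of $A$ on it. Let $z-z_1$ solve the Neumann problem in $D_r$ with matrix $A$ and datum $H$. Let $z_1-z_2$ solve the Neumann problem in $D_{r/2}$ with matrix $\bar A$ and datum $(\bar A-A)\nabla z_1$. After a linear change of variables, $z_2$ is harmonic and satisfies the Neumann condition on a convex wall. In these variables $|\nabla z_2|^2$ is a subsolution, by \eqref{grisvard}. The local maximum principle for this function and Meyers' estimate for $z_1$ give, for $r\le r_*(\eta)$,
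\[
\sup_{D_{r/4}}|\nabla z_2|^2\le C_1\fint_{D_r}\Psi,\qquad \fint_{D_{r/4}}|\nabla z-\nabla z_2|^2\le C\eta\fint_{D_r}\Psi,
\]
where $C$ and $C_1\ge1$ are independent of $\eta$.

Let $\lambda>\lambda_0=Cr_*^{-n}\int\Psi$. For almost every $x$ with $\Psi(x)>\lambda$, take the largest radius $r\le r_*$ with $\fint_{D_r(x)}\Psi=\lambda$. It is less than $r_*/20$. Vitali's lemma selects disjoint sets $D_{r_i}(x_i)$ of this kind such that the $D_{5r_i}(x_i)$ cover $\{\Psi>\lambda\}$ up to a null set. We apply the two estimates with $r=20r_i$ and obtain
\[
\int_{\{|\nabla z|^2>4C_1\lambda\}}|\nabla z|^2\le C\eta\lambda\sum_i|D_{r_i}(x_i)|\le C\eta\int_{\{\Psi>\lambda/2\}}\Psi .
\]
Multiplying by $\lambda^{p/2-2}$ and integrating gives $\int|\nabla z|^p\le C\lambda_0^{p/2}+C\eta\int\Psi^{p/2}$. Taking $\eta$ small and using $\|\nabla z\|_2\le C\|H\|_2$ proves \eqref{Lp}.

For \eqref{Lploc}, apply \eqref{Lp} to $\chi(z-\fint_{D_r}z)$, where $\chi$ is a cut-off, after subtracting from each test function its mean on $D_r$. By the Sobolev-Poincar\'e inequality, this improves $\nabla z\in L^s$ to $\nabla z\in L^{s_1}$ on a smaller ball, with $1/s_1=\max(1/p,1/s-1/n)$ and scale-invariant constants. Finitely many steps give the result.
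\end{proof}

\begin{lemma}\label{lemma-lift}
Let $F_k^{(j)}$ and $\nabla\Pi_k^{(j)}$ be smooth on $\overline\Omega_k$. Assume that they tend to zero in $L^a$ for $j=0$ and in $L^{a/j}$ for $1\le j\le N-2$, and that they vanish for $j=N-1$. Then there are smooth $F_k$ and $\nabla\Pi_k$, vanishing for $t\ge1$, which have these time derivatives at $t=0$ and whose norms \eqref{sourcenorm} tend to zero.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ near $0$ and supported in $(-1,1)$. We lift each coefficient $h$ of order $j$ separately and add the results. For $j=0$ we take $\chi(t)h$. For $1\le j\le N-2$ we take
\[
H=\frac{t^j}{j!}\chi(t\Lambda)h,\qquad \Lambda=(1+|h|^2)^{\frac{1-\varsigma}{2j}},\qquad \varsigma=\frac{a/q-1}{N}\in(0,1).
\]
Then $|\pa_t^iH|\le C|h|\Lambda^{i-j}\mathbf 1_{\{t\Lambda\le1\}}$. The contribution of the set $\{|h|\le1\}$ tends to zero in every $L^p$ with $p<\infty$.

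On $\{|h|>1\}$, for $i\le N-1$, we have $|\pa_t^iH|\le C|h|^{e_i/j}$ with $e_i=i+\varsigma(j-i)\le a/q_i$. At the top order, $|\pa_t^NH|\le Ct^{\varsigma-1}|h|^{e/j}$ with
\[
e=j+(1-\varsigma)(N-1-j+\varsigma)\le N-1=a/2 .
\]
Since $\int|h|^{a/j}\to0$, all the norms in \eqref{sourcenorm} tend to zero.

The vector field obtained by lifting the $\nabla\Pi_k^{(j)}$ need not be a gradient, so we replace it by its $L^2(\Omega_k)$ projection onto gradients. This preserves smoothness and the time derivatives at $t=0$. The projection is uniformly bounded on $L^p$, by \eqref{Lp} with $A=\mathbb I$.
\end{proof}

\end{document}
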